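\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem*{thmain}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\LL}{\mathbb L}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Fc}{\mathcal F}
\newcommand{\ls}{\log^*}

\begin{document}

\title[Ends of critically periodic curves]
{Ends of critically periodic curves of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the ends of curves formed by polynomials with a critical point of
period $p$. For Milnor's cubic curves we find the asymptotics of the number of
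escape regions, the one term in the genus for which no formula is known: it has
order $3^p/2^{\ls p}$, where $\ls$ is the iterated logarithm. The proof takes
all pullbacks defined by a critical portrait at once, and works in every degree.
\end{abstract}

\maketitle

\section{Introduction}

Parameter curves along which a critical point is periodic are a basic tool in
the study of cubic polynomials. They (1) are slices of the parameter space to
which one-dimensional methods apply, (2) approximate the bifurcation currents,
and (3) pass through the centers of all bounded hyperbolic components. Following
Milnor \cite{mil09}, write
\[
F_{a,v}(z)=z^3-3a^2z+2a^3+v,
\]
and let $\Sc_p$ be the set of pairs $(a,v)\in\C^2$ for which the critical point
$a$ has exact period $p$. This is a smooth affine curve. The components of the
part of $\Sc_p$ where the other critical point escapes to infinity are called
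\emph{escape regions}. They are punctured disks, one for each end of $\Sc_p$. Let
$N_p$ be their number.

The problem of determining the topology of $\Sc_p$ goes back to \cite{mil09}. The
curve is now known to be connected \cite{ak23}, and its Euler characteristic is
known \cite{bkm10}. Hence the genus is determined by $N_p$. This number can be
computed for each given $p$ \cite{ds13}, but no formula for it has been found.
As far as we know, its order of growth has not been determined either. We find
the asymptotics of $N_p$. It also shows that no linear recurrence with polynomial
coefficients can describe $N_p$.

The method resembles that of Blokh, Oversteegen and Timorin \cite{bot26},
who attach a canonical lamination to an arbitrary critical portrait. A pullback
is ambiguous when it passes through a critical value. Instead of making choices,
they keep all pullbacks in one family, called a \emph{web}, and then merge those
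that meet into \emph{piles}. We make a similar construction with balls in the field of Puiseux
series, which is the natural field of definition of the ends of $\Sc_p$. The
members of the web are indexed by words, and piles become classes of words. It
turns out that every word can serve as the address of the critical value, and
that the size of its pile counts the parameters with this address. So a question
about $\Sc_p$ becomes a question about a sequence of independent random letters.

Let $\ls y$ be the number of times the logarithm has to be applied to $y$ to get
a number not exceeding $1$. We write $A\sim B$ if $A/B\to1$, and $A\asymp B$ if
$A/B$ stays between two positive constants.

\begin{thmain}
There is a continuous non-increasing function $\Lambda:[1,\infty)\to(0,\infty)$
with $\Lambda(3^y)=\Lambda(y)/2$ such that
\[
N_p\sim 2\cdot 3^{p-1}\Lambda(p)\qquad\text{as } p\to\infty.
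\]
In particular, $N_p\asymp 3^p/2^{\ls p}$.
\end{thmain}

The version for arbitrary degree is Theorem \ref{t:general}. The reduction to
words is Theorem \ref{t:roots}, and the count is carried out in Section
\ref{s:count}.

\section{Previous work and notation}

The degree of $\Sc_p$ is determined by $\sum_{q\mid p}\deg\Sc_q=3^{p-1}$. Each
escape region winds around $a=\infty$ a certain number of times, called its
\emph{multiplicity}, and the multiplicities add up to $\deg\Sc_p$
\cite{mil09}. Thus $N_p\le\deg\Sc_p$. Bonifant, Kiwi and Milnor \cite{bkm10}
proved that $\Sc_p$ has Euler characteristic $(2-p)\deg\Sc_p$, and Arfeux and Kiwi
\cite{ak23} proved that $\Sc_p$ is irreducible. Therefore its genus is
\begin{equation}\label{e:genus}
g_p=1+\tfrac12\bigl((p-2)\deg\Sc_p-N_p\bigr).
\end{equation}
DeMarco and Schiff \cite{ds13} used the classification of basins of infinity due
to DeMarco and Pilgrim \cite{dp17} to compute $N_p$ for $p\le26$.

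A single escape region is well understood. Branner and Hubbard \cite{bh92}
showed that the moduli in the critical nest of a cubic polynomial are given by
powers of $2$, and studied the resulting monodromy. Kiwi \cite{kiw06} rebuilt
this theory over Puiseux series and related dynamical balls to parameter balls.
It is shown in \cite{bkm10} that an escape region and its multiplicity can be read
off from the leading terms of the critical orbit. So in the cubic case Lemmas
\ref{l:geom}, \ref{l:stable} and \ref{l:ram} below are versions of known facts.
We prove them from scratch since we need them in all degrees. Calegari
\cite{cal24} counts parameter pieces by means of a lamination, and relates one of
his counts to unbordered words. The levels $L_j$ of Section \ref{s:random} form
the principal nest of Lyubich \cite{lyu97}. Its tower-like growth for typical
parameters is familiar from the work of Avila and Moreira \cite{am05} on real
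quadratic maps. From \cite{bot26} we take some terminology, but
no theorems. What is new here is the asymptotic count, together with the
description by uniformly distributed words on which it rests.

Let $\K=\C((t))$. Its algebraic closure $\overline\K$ is the field of Puiseux
series. The completion $\LL$ of $\overline\K$ is algebraically closed. Every
nonzero $z\in\LL$ has a \emph{leading term} $\alpha t^q$; we set $\nu(z)=q$ and
$|z|=e^{-q}$. Let $\Oc=\{z\in\LL:|z|\le1\}$. Balls have radii in $|\LL^*|$, and
are closed unless stated otherwise. The \emph{depth} of a ball $B$ of radius
$\rho$ is $\delta(B)=-\log\rho$. Its \emph{residue classes} are the open balls of
radius $\rho$ contained in it. Two standard facts will be used.

\begin{enumerate}
\item[(F1)] The only extension of $\K$ of degree $\mu$ in $\overline\K$ is
$\C((t^{1/\mu}))$. The valuations of its nonzero elements lie in $\frac1\mu\Z$.
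\item[(F2)] Let a polynomial $g$ map a ball $B$ onto $\Oc$, and let a polynomial
$h$ satisfy $|h-g|<1$ on $B$. Then, for every $y\in\Oc$, the polynomials $g-y$ and
$h-y$ have the same number of zeros, counted with multiplicity, in each residue
class of $B$.
\end{enumerate}
Fact (F2) is Rouch\'e's theorem. It holds since $g$ and $h$ have the same
nonconstant reduction on $B$.

\section{Problem statement and main results}

Fix integers $d>k\ge2$. Fix a complex polynomial $P$ of degree $d$ whose lowest
term is $z^k$ and whose nonzero roots are simple. Consider the family
\[
f_c(z)=\lambda P(z)+c .
\]
The point $0$ is critical of local degree $k$, and $c$ is its image. The pairs
$(\lambda,c)$ for which $0$ has exact period $p$ form an algebraic curve. The
problem is to find the number $n_p$ of its ends over $\lambda=\infty$.

Put $\lambda=1/t$. Then $\Psi_n(c)=f_c^n(c)$ is a polynomial in $c$ of degree
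$d^n$ with coefficients in $\K$.

\begin{dfn}[Roots]
A \emph{$p$-root} is a zero $c\in\overline\K$ of $\Psi_{p-1}$, i.e., a solution of
$f^p_c(0)=0$. Its \emph{period} is the period of $0$ under $f_c$. Its
\emph{ramification index} is $\mu(c)=[\K(c):\K]$.
\end{dfn}

By the Newton--Puiseux theorem, the ends in question correspond to the Galois
orbits of the $p$-roots of period $p$. Hence
\begin{equation}\label{e:np}
n_p=\sum_c\frac1{\mu(c)},
\end{equation}
where $c$ runs over the distinct $p$-roots of period $p$.

Set $T(x)=d^x$. From now on, $\ls$ is taken to base $d$. Thus, for $y>0$, we have
$\ls y=n$ if and only if $y\in T^n((0,1])$. Changing the base to another integer
changes $\ls$ by a bounded amount.

\begin{thm}\label{t:general}
There is a continuous non-increasing function $\Lambda:[1,\infty)\to(0,\infty)$,
depending only on $d$ and $k$, such that
\[
\Lambda(d^y)=\Lambda(y)/k,\qquad \Lambda(y^2)\sim\Lambda(y),\qquad
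\Lambda(y)\asymp k^{-\ls y},
\]
and $n_p\sim d^{p-1}\Lambda(p)$ as $p\to\infty$.
\end{thm}

The function in the Main Theorem is the one with $d=3$ and $k=2$. The next two
corollaries concern that case.

\begin{cor}\label{c:genus}
We have $N_{p+1}/N_p\to3$ and $N_p/\deg\Sc_p\to0$. Moreover,
\[
g_p=3^{p-1}\Bigl(\frac{p-2}2-(1+o(1))\Lambda(p)\Bigr).
\]
\end{cor}

\begin{cor}\label{c:holo}
No sequence of integers $b_p\sim N_p$ satisfies a nontrivial linear recurrence
whose coefficients are polynomials in $p$.
\end{cor}

\section{Pullbacks}

We first label the inverse branches of $f_c$.

\begin{dfn}[Letters]
The regular $k$-gon with a vertex at $1$ plays the role of a critical portrait for
$z\mapsto z^k$. It cuts the unit circle into $k$ arcs, which we take to be
half-open. These arcs are the \emph{critical letters}. The $d-k$ nonzero roots of
$P$ are the \emph{non-critical letters}. A \emph{word} is a sequence of letters,
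and $|u|$ is the length of a word $u$.
\end{dfn}

Let $c\in\Oc$. The set $f_c^{-1}(\Oc)=\{|P(z)|\le|t|\}$ is the union of the
\emph{central ball} $\{|z|\le|t|^{1/k}\}$ and the balls $\{|z-\zeta|\le|t|\}$,
where $\zeta$ is a non-critical letter. Each of the latter is mapped onto $\Oc$ by
a similarity of ratio $|\lambda|$. On the central ball we have $P=h^k$, where
$h(z)=z+\cdots$ is a power series with complex coefficients. The map $h$ is an
isometry of the central ball onto itself, and it preserves leading terms. In the
coordinate $h$, the map $f_c$ is $z\mapsto\lambda z^k+c$.

\begin{dfn}[Pullbacks of balls]
Let $E\subset\Oc$ be an open or closed ball, and let $x$ be a letter. The
\emph{pullback} $x_c(E)$ is defined as follows.
\begin{enumerate}
\item If $x=\zeta$ is non-critical, it is the preimage of $E$ in
$\{|z-\zeta|\le|t|\}$.
\item If $x$ is critical and $c\in E$, it is the whole preimage of $E$ in the
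central ball. This is a ball containing $0$.
\item If $x$ is critical and $c\notin E$, then all points of $E-c$ have the same
leading term. The preimage of $E$ in the central ball consists of $k$ balls, whose
leading coefficients are the $k$-th roots of one complex number. We let $x_c(E)$
be the ball for which the argument of this coefficient lies in the arc $x$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{l:pull}
Pullbacks have the following properties.
\begin{enumerate}
\item The ball $x_c(E)$ depends only on $x$ and the set $E-c$, and it increases with
$E$. If $E$ is closed, then the pullback of a residue class of $E$ is a residue
class of $x_c(E)$, and $f_c$ maps residue classes of $x_c(E)$ onto residue classes
of $E$.
\item The $d$ pullbacks of $E$ cover $f_c^{-1}(E)$. If $c\in E$, then the $k$
pullbacks given by critical letters coincide, and this ball covers $E$ with degree
$k$. Apart from this case, the pullbacks are pairwise disjoint, do not contain $0$,
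and are mapped onto $E$ by similarities.
\item If $E$ is closed and $B=x_c(E)$, then
\[
\delta(B)=\delta(E)+1-(k-1)\min_{z\in B}\nu(z).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The map $z\mapsto z^k$ takes the ball of radius $\rho$ about $0$ onto the ball of
radius $\rho^k$ about $0$, with degree $k$. Since the residue field is $\C$, on each
open ball $\{|z-z_0|<|z_0|\}$ this map is a similarity of ratio $|z_0|^{k-1}$, and
its image is $\{|z-z_0^k|<|z_0|^k\}$. Together with the above description of $f_c$,
this gives (1) and (2). For a non-critical letter, $\nu=0$ on $B$ and
$\delta(B)=\delta(E)+1$. If $0\in B$, then $\min_B\nu=\delta(B)$ and
$k\delta(B)=\delta(E)+1$. In the remaining case $\nu$ is constant on $B$, and $f_c$
has ratio $|\lambda||z|^{k-1}$ there. This proves (3).
\end{proof}

\section{Webs and piles}

We now iterate all the pullbacks at the same time.

\begin{dfn}[Webs and addresses]
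For $c\in\Oc$, put $D_c(\varnothing)=\Oc$ and $D_c(xu)=x_c(D_c(u))$. The family of
all balls $D_c(u)$, indexed by words, is the \emph{web} of $c$. We call $D_c(u)$ a
ball of \emph{level} $|u|$. A word $w$ is an \emph{address} of $c$ if $c\in D_c(w)$.
\end{dfn}

Two balls of level $l$ are equal or disjoint, and the union of these balls is
$f_c^{-l}(\Oc)$. For letters $x,y$ we have $f_c(D_c(xu))=D_c(u)$ and
$D_c(uy)\subset D_c(u)$. The balls of level $l+1$ inside a ball of level $l$ are its
\emph{children}.

Different words may give the same ball. The next definition records this without
any reference to $c$.

\begin{dfn}[Piles and critical words]\label{d:pile}
Fix a word $w=w_1\dots w_n$, where $n=\infty$ is allowed. We define a relation
$\approx$ between words of equal length at most $n+1$, by induction on the length.
The empty word is related to itself. A word $xu$ is \emph{critical} if $x$ is a
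critical letter and $u\approx w_1\dots w_{|u|}$. We put $xu\approx x'u'$ if
$u\approx u'$ and either $x=x'$ or both words are critical. The classes of
$\approx$ are called \emph{piles}. Let $\kappa(u)$ be the number of nonempty critical
suffixes of $u$, including $u$ itself if it is critical.
\end{dfn}

\begin{lem}\label{l:piles}
The relation $\approx$ is an equivalence, and the following holds.
\begin{enumerate}
\item The critical words of a given length form one pile. Subwords occupying the
same positions in equivalent words are equivalent. Nonempty prefixes of critical
words are critical.
\item The pile of $u$ has $k^{\kappa(u)}$ elements.
\item On words of length $l$, the relation $\approx$ depends only on
$w_1\dots w_{l-1}$. If $n$ is finite and $w'\approx w$, then $w'$ and $w$ define the
same relation.
\end{enumerate}
\end{lem}

\begin{proof}
All claims are proved by induction on the length. The pile of $xu$ consists of the
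words $x'u'$ with $u'\approx u$, where $x'$ is any critical letter if $xu$ is
critical, and $x'=x$ otherwise. This shows that $\approx$ is an equivalence, and
gives (2) and the first claim of (1).

Suffixes of equivalent words are equivalent by definition. Suppose that the same is
known for prefixes of words of length $l$. If $xu$ is critical and $|u|=l$, then
each prefix of $u$ is equivalent to the corresponding prefix of $w$. So the
nonempty prefixes of $xu$ are critical. It follows that corresponding prefixes of
equivalent words of length $l+1$ are equivalent. This proves (1).

Finally, the relation in length $l+1$ depends only on the relation in length $l$
and on the pile of $w_1\dots w_l$. Together with (1), this gives (3).
\end{proof}

Let $\kappa_l$ be the common value of $\kappa$ on the critical words of length $l$.
Put $\kappa_0=0$ and
\[
\gamma(m)=\sum_{l=1}^m k^{-\kappa_l},\qquad \gamma(0)=0 .
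\]
Let $m(u)$ be the length of the longest critical prefix of $u$, with $m(u)=0$ if
there is none.

\begin{lem}\label{l:geom}
Let $w$ be an address of $c$ of length $n$. For words and balls of level at most
$n+1$, the following holds.
\begin{enumerate}
\item We have $D_c(u)=D_c(u')$ if and only if $u\approx u'$. A nonempty word $u$ is
critical if and only if $0\in D_c(u)$. The degree of $f_c^{|u|}:D_c(u)\to\Oc$ is
$k^{\kappa(u)}$.
\item Distinct children of a ball lie in distinct residue classes of it, and
$\delta(D_c(uy))=\delta(D_c(u))+k^{-\kappa(uy)}$.
\item The ball $C_l$ of level $l$ that contains $0$ has depth $\gamma(l)$. The
minimum of $\nu$ on $D_c(u)$ is $\gamma(m(u))$. If $m(u)<|u|$, then $\nu$ is constant
on $D_c(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $|u|\le n$, we have $c\in D_c(u)$ if and only if
$D_c(u)=D_c(w_1\dots w_{|u|})$. So the claims follow by induction from Lemma
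\ref{l:pull}(2).

(2) This is clear for the children of $\Oc$. Let $B$ be a ball of level $l$, where
$1\le l\le n$. Its children are the pullbacks of the children of $f_c(B)$ that lie in
$B$. If $0\notin B$, then $f_c|_B$ is a similarity, no child of $B$ contains $0$, and
we are done by induction. If $0\in B$, then $c\in f_c(B)$. Since $l\le n$, the point
$c$ lies in a child of $f_c(B)$. This child has one pullback in $B$. That pullback
contains $0$, and the difference of depths is divided by $k$. Any other child of
$f_c(B)$ lies in a residue class not containing $c$. That class has $k$ pullbacks in
$B$, each mapped onto it by a similarity, so the difference of depths is preserved.
Since $\kappa(xuy)-\kappa(uy)$ is $1$ if $xuy$ is critical and $0$ otherwise, (2)
follows.

(3) The first claim follows from (2). If $m=m(u)<|u|$, then $D_c(u)$ lies in a child
of $C_m$ other than $C_{m+1}$. Hence it lies in a residue class of $C_m$ that does not
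contain $0$, and on such a class $\nu=\gamma(m)$. If $m=|u|$, then $D_c(u)=C_m$.
\end{proof}

\section{Every word is an address}

The web depends on $c$, so it is not obvious that a given word is an address of some
parameter. We need to know that the ball containing the critical value is smaller
than all its images. This comes from the following property of words.

\begin{lem}\label{l:returns}
Let $w$ be a word of length $n$, and put $m_i=m(w_i\dots w_n)$. Then for
$1\le j\le n$ we have
\[
S(j):=\sum_{i=1}^j\gamma(m_i)<\frac j{k-1}.
\]
\end{lem}

\begin{proof}
Let $w_0$ be a critical letter, and write $w[a,b)=w_a\dots w_{b-1}$. The critical
words of length $l$ are those equivalent to $w[0,l)$. In particular,
\begin{equation}\label{e:shift}
w[i,i+m_i)\approx w[0,m_i).
\end{equation}
We use induction on $j$. Choose $i\in\{1,\dots,j\}$ for which $i+m_i$ is maximal.

Suppose that $i<j$. For $i<h\le j$ with $m_h>0$, the critical word $w[h,h+m_h)$ is a
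subword of $w[i,i+m_i)$. By \eqref{e:shift}, the word $w[h-i,h-i+m_h)$ is critical as
well, and so $m_h\le m_{h-i}$. Hence $S(j)\le S(i)+S(j-i)$, and we are done by
induction.

Suppose that $i=j$. The number $S(j)$ is the sum of $k^{-\kappa_l}$ over all pairs
$(h,l)$ with $1\le h\le j$ and $1\le l\le m_h$. We claim that distinct pairs with the
same value of $\kappa_l$ have distinct values of $h+l$ modulo $j$. Indeed, let
$\kappa_l=\kappa_{l'}$ and $h'+l'=h+l+aj$ with $a\ge0$. Since $h'+l'\le j+m_j$, we can
use \eqref{e:shift} $a$ times to shift the critical word $w[h,h+l)$ to the right by
$j$. We see that $w[0,h'+l')$ has critical suffixes of lengths $l$ and $l'$. Of two
distinct critical suffixes, the longer one has the larger value of $\kappa$. So
$l=l'$. Then $h'=h+aj$, which forces $a=0$ and proves the claim.

Thus, for each $s\ge1$, at most $j$ pairs have $\kappa_l=s$. As there are finitely
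many pairs, $S(j)<j\sum_{s\ge1}k^{-s}=j/(k-1)$.
\end{proof}

\begin{lem}\label{l:stable}
Let $w$ be an address of $c$ of length $n$, and put $B=D_c(w)$. Then for every
$c'\in B$ the following holds.
\begin{enumerate}
\item We have $D_{c'}(w)=B$. The pullback along $w$ of any residue class of $\Oc$ is
the same for $c'$ as for $c$.
\item We have $|\Psi_n(c')-f_c^n(c')|<1$.
\end{enumerate}
In particular, $\Psi_n$ has exactly $k^{\kappa(w)}$ zeros in $B$, counted with
multiplicity.
\end{lem}

\begin{proof}
Let $B_j=f_c^j(B)=D_c(w_{j+1}\dots w_n)$, and let $\rho_j$ be its radius. By Lemmas
\ref{l:pull}(3), \ref{l:geom}(3) and \ref{l:returns}, for $1\le j\le n$ we have
\[
\delta(B_0)-\delta(B_j)=j-(k-1)S(j)>0.
\]
Hence $|c'-c|\le\rho_0<\rho_j$. It follows that $E-c'=E-c$ whenever $j\ge1$ and $E$ is
$B_j$ or one of its residue classes. Now (1) follows from Lemma \ref{l:pull}(1) by
descending induction on $j$.

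Let $z\in B$. We claim that $f_{c'}^j(z)$ and $f_c^j(z)$ lie in the same residue class
of $B_j$. This is trivial for $j=0$. It passes from $j$ to $j+1$, because $f_c$ maps
residue classes to residue classes and $|f_{c'}-f_c|=|c'-c|<\rho_{j+1}$. Taking $j=n$
and $z=c'$, we get (2). The last claim follows from (F2) and Lemma \ref{l:geom}(1).
\end{proof}

We can now match words with roots.

\begin{thm}\label{t:roots}
For each $n\ge0$, the zeros of $\Psi_n$, listed with multiplicity, can be indexed by
the words of length $n$ in such a way that each word $w$ is an address of the
corresponding zero $c(w)$.
\end{thm}

\begin{proof}
First we show by induction that every finite word is an address of some parameter.
This is clear for the empty word. Let $w$ be an address of $c$ of length $n$, let
$B=D_c(w)$, and let $y$ be a letter. The ball $D_c(y)$ of level one does not depend on
$c\in\Oc$. Let $V$ be the residue class of $\Oc$ containing it, and let $U$ be the
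pullback of $V$ along $w$. Then $U$ is a residue class of $B$, and $f_c^n(U)=V$.

By Lemma \ref{l:stable}(2) and (F2), there is $c'\in U$ with $\Psi_n(c')\in D_c(y)$.
Then $f_{c'}^{n+1}(c')\in\Oc$, so $c'$ lies in a child of $D_{c'}(w)=B$. By Lemma
\ref{l:stable}(1), the child $D_{c'}(wy)$ is contained in $U$. By Lemma
\ref{l:geom}(2), applied to $c'$, only one child meets $U$. Hence $wy$ is an address of
$c'$.

By Lemma \ref{l:piles}(3), the words of length $n$ are partitioned into classes, the
class of $w$ being its pile for the relation defined by $w$ itself. In each class
choose a word $w$, and a parameter $c$ with address $w$. By Lemmas \ref{l:stable}(1)
and \ref{l:geom}(1), the addresses of length $n$ of any point of $D_c(w)$ are exactly
the words in this class. So the balls chosen for different classes are disjoint. By
Lemmas \ref{l:stable} and \ref{l:piles}(2), each of them contains as many zeros of
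$\Psi_n$ as there are words in its class. This accounts for $d^n$ zeros, which is all
of them.
\end{proof}

\section{Ramification of roots}

Let $c$ be a $p$-root, and put $z_i=f_c^i(0)$. By Theorem \ref{t:roots}, the whole cycle
lies in $\Oc$. So $c$ has addresses of every length. By Lemma \ref{l:geom}, the balls
$C_l$ and the numbers $\kappa_l$ and $\gamma(l)$ are defined for all $l$, and do not
depend on the choice of an address. Put
\[
m_i(c)=\sup\{l: z_i\in C_l\}.
\]
If $w$ is an address of $c$, and $i,l\ge1$ satisfy $i+l-1\le|w|$, then
\begin{equation}\label{e:dict}
z_i\in C_l\quad\text{if and only if}\quad w_i\dots w_{i+l-1}\text{ is critical}.
\end{equation}
If $m_i(c)$ is finite, then $\nu(z_i)=\gamma(m_i(c))$ by Lemma \ref{l:geom}(3).

\begin{lem}\label{l:ram}
Let $c$ be a $p$-root.
\begin{enumerate}
\item If $m_i(c)$ is finite, then the denominator of $\gamma(m_i(c))$ divides $\mu(c)$.
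\item Suppose that, for all $1\le i<p$, the number $m_i(c)$ is finite and
$q\gamma(m_i(c))\in\Z$, where $q$ is a positive integer. Then $c$ is a simple zero of
$\Psi_{p-1}$, its period is $p$, and $\mu(c)$ divides $q$.
\end{enumerate}
\end{lem}

\begin{proof}
Claim (1) follows from (F1), since $z_i\in\K(c)$. In (2), the period is $p$ because
$z_i=0$ would give $m_i(c)=\infty$.

Let $\sigma$ be an automorphism of $\overline\K$ over $\C((t^{1/q}))$. Put
$c'=\sigma(c)$ and $z_i'=\sigma(z_i)$. Then $c'$ is a $p$-root, and $(z_i')$ is its
cycle. For $1\le i<p$ we have $\nu(z_i)\in\frac1q\Z$, so $z_i$ and $z'_i$ have the same
leading term. Let
\[
A_i=\lambda\,\frac{P(z_i)-P(z_i')}{z_i-z_i'},
\]
which is understood as $\lambda P'(z_i)$ if $z_i=z_i'$. If $z_i$ is in the central ball,
then the fraction has the same leading term as $kz_i^{k-1}$. Otherwise its leading term
is $P'(\zeta)\ne0$ for a non-critical letter $\zeta$. In both cases
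$\nu(A_i)=-1+(k-1)\gamma(m_i(c))$. Apply Lemma \ref{l:returns} to an address of $c$ that
is long enough to have $m_i=m_i(c)$ for all $i<p$. We obtain $|A_1\cdots A_j|>1$ for
$1\le j<p$.

Now $z_{i+1}-z'_{i+1}=A_i(z_i-z_i')+(c-c')$, and $z_p=z'_p=0$. Therefore
\[
0=(c-c')\,A_1\cdots A_{p-1}
\Bigl(1+\frac1{A_1}+\dots+\frac1{A_1\cdots A_{p-1}}\Bigr).
\]
The last factor has absolute value $1$, so $c'=c$. Thus $c\in\C((t^{1/q}))$, and $\mu(c)$
divides $q$. If $\sigma$ is the identity, then the nonzero coefficient of $c-c'$ above
is $\Psi'_{p-1}(c)$. Hence $c$ is a simple zero.
\end{proof}

\begin{ex}
Let $d=3$, $k=2$ and $p=4$. There are four words $w_1w_2w_3$ in which $w_2$ is the only
non-critical letter. For each of the corresponding roots, $m_1(c)=1$, $m_2(c)=0$ and
$m_3(c)=2$. Also, $\kappa_1=1$ and $\kappa_2=2$. So the valuations of $z_1,z_2,z_3$ are
$\frac12$, $0$, $\frac34$. By Lemma \ref{l:ram}, we have $\mu(c)=4$, and the four roots
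make up a single end. \hfill$\Box$
\end{ex}

\section{Returns in a random word}\label{s:random}

In this section $w=w_1w_2\dots$ is an infinite word whose letters are independent and
uniformly distributed. Critical words are understood with respect to $w$. Put
$\theta=k/d<1$.

\subsection{Principal levels}

\begin{dfn}[Principal levels]
Put $L_1=1$. Given $L_j$, let $r_j$ be the least $r\ge1$ for which
$w_r\dots w_{r+L_j-1}$ is critical, and put $L_{j+1}=L_j+r_j$.
\end{dfn}

We will see in \eqref{e:late} that all these numbers are almost surely finite. Since
prefixes of critical words are critical, $r_{j+1}\ge r_j$.

\begin{lem}\label{l:denom}
We have $\kappa_l<j$ for $l<L_j$, and $\kappa_{L_j}=j$. Consequently, the denominator of
$\gamma(L_j)$ is exactly $k^j$, and $k^j\gamma(l)\in\Z$ for all $l<L_{j+1}$.
\end{lem}

\begin{proof}
The case $j=1$ is clear. For $l\ge1$ we have $\kappa_l=1+\kappa_{l'}$, where $l'$ is the
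length of the longest critical suffix of $w_1\dots w_{l-1}$, or $0$ if there is none. If
$l'\ge L_j$, then a critical word of length $L_j$ starts at position $l-l'$, and so
$l-l'\ge r_j$. Hence $l'<L_j$ for $l<L_{j+1}$, and $l'=L_j$ for $l=L_{j+1}$. This gives
the induction step. It follows that $k^j\gamma(L_j)$ is an integer congruent to $1$
modulo $k$, and that $k^j\gamma(l)\in\Z$ for $l<L_{j+1}$.
\end{proof}

The number $L_j-1$ is a stopping time. Let $\Fc_j$ be the $\sigma$-algebra of events
determined by $w_1\dots w_{L_j-1}$. Given $\Fc_j$, the $k^j$ critical words of length
$L_j$ are known, and the letters $w_i$ with $i\ge L_j$ are independent and uniform.

\begin{lem}
Let $r,n\ge1$ be integers, and put $s=\min(r,L_j)$. Then
\begin{align}
\Prob(r_j=r\mid\Fc_j)&\le\min(\theta^s,\;k^jd^{-s}),\label{e:point}\\
\Prob(r_j>nL_j\mid\Fc_j)&\le(1-d^{-L_j})^n.\label{e:late}
\end{align}
\end{lem}

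\begin{proof}
The last $s$ letters of $w_r\dots w_{r+L_j-1}$ have indices at least $L_j$. If $r_j=r$,
they form a suffix of a critical word of length $L_j$. There are at most $k^j$ such
suffixes. They all lie in one pile, so there are also at most $k^s$ of them. This gives
\eqref{e:point}. For \eqref{e:late}, consider the $n$ disjoint blocks of length $L_j$
starting at $L_j,2L_j,\dots,nL_j$. If $r_j>nL_j$, then none of them is critical.
\end{proof}

\subsection{Growth of principal levels}

We use L\'evy's form of the Borel--Cantelli lemma \cite[Theorem 12.15]{wil91}: if
$A_j\in\Fc_{j+1}$, then almost surely on the event
$\sum_j\Prob(A_j\mid\Fc_j)<\infty$ only finitely many $A_j$ occur.

\begin{lem}\label{l:tower}
Almost surely, $|\log_dL_{j+1}-L_j|\le\sqrt{L_j}$ for all large $j$.
\end{lem}

\begin{proof}
By \eqref{e:point}, each value of $r_j$ has conditional probability at most $\theta$. So
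almost surely the non-decreasing sequence $r_j$ is not eventually constant, and
$r_j\to\infty$.

Put $b=\theta^{-1/2}>1$. Both $r_j$ and $L_j$ are at least $r_{j-1}$, so \eqref{e:point}
gives
\[
\Prob(r_j\le b^{r_{j-1}}\mid\Fc_j)\le b^{r_{j-1}}\theta^{r_{j-1}}=b^{-r_{j-1}}.
\]
Take $M$ so large that $b^x\ge2x$ for $x\ge M$. After the first index at which
$r_j\ge M$, the probability that the inequality $r_j>b^{r_{j-1}}$ ever fails is at most
$\sum_{n\ge0}b^{-2^nM}$. This sum tends to $0$ as $M\to\infty$. Hence almost surely
$r_j>b^{r_{j-1}}$ for all large $j$. In particular, $r_j$ and $L_j$ grow faster than any
exponential function of $j$.

Using \eqref{e:point} separately for $r<L_j$ and $r\ge L_j$, and then \eqref{e:late}, we
get
\begin{align*}
\Prob\bigl(r_j\le d^{L_j-\sqrt{L_j}}\mid\Fc_j\bigr)
&\le\frac{\theta^{r_{j-1}}}{1-\theta}+k^jd^{-\sqrt{L_j}},\\
\Prob\bigl(r_j>L_j^2d^{L_j}\mid\Fc_j\bigr)&\le e^{-L_j}.
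\end{align*}
The right-hand sides are almost surely summable. So for all large $j$ we have
$d^{L_j-\sqrt{L_j}}<r_j\le L_j^2d^{L_j}$, which implies the lemma.
\end{proof}

Thus the principal levels nearly form an orbit of $T(x)=d^x$. They are shadowed by a
true orbit.

\begin{lem}\label{l:shadow}
There are random variables $\xi\in(0,1]$ and $\eta\in\Z$ such that, almost surely, the
numbers $X_j=T^{j-\eta}(\xi)$, $j\ge\eta$, satisfy $|X_j-L_j|\le2\sqrt{L_j}$ for all
large $j$. The distribution of $\xi$ has no atoms.
\end{lem}

\begin{proof}
Let $I_j=[L_j-2\sqrt{L_j},L_j+2\sqrt{L_j}]$. By Lemma \ref{l:tower}, for large $j$ the map
$\log_d$ sends $I_{j+1}$ into $I_j$, and it contracts distances there by a factor of at
least $2$. The $n$-th image of $I_{j+n}$ therefore shrinks to a point $X_j\in I_j$ as
$n\to\infty$, and $X_{j+1}=T(X_j)$. The intervals $T^n((0,1])$, $n\ge0$, partition
$(0,\infty)$. So this orbit determines $\xi$ and $\eta$.

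Fix $\xi_0\in(0,1]$ and $\eta_0\in\Z$, and put $x_j=T^{j-\eta_0}(\xi_0)$. If
$(\xi,\eta)=(\xi_0,\eta_0)$, then for all large $j$ the event
\[
A_j=\bigl\{\tfrac34x_j\le L_j\le2x_j,\quad|L_{j+1}-x_{j+1}|\le3\sqrt{x_{j+1}}\bigr\}
\]
occurs. Let $j$ be large. Given $\Fc_j$, the event $A_j$ allows at most
$7\sqrt{x_{j+1}}=7d^{x_j/2}$ values of $r_j$, all greater than $L_j$. By
\eqref{e:point}, we get $\Prob(A_j)\le7k^jd^{-x_j/4}$, which tends to $0$. Hence the event
$(\xi,\eta)=(\xi_0,\eta_0)$ has probability zero.
\end{proof}

\begin{lem}\label{l:window}
The probability that some $X_j$ belongs to $[\sqrt y,y^2]$ tends to $0$ as $y\to\infty$.
\end{lem}

\begin{proof}
Apply $\log_d$ to the interval $[\sqrt y,y^2]$ until its left endpoint falls in $(1,d]$,
and call the result $I$. After two steps the length is $\log_d4$. Each further step
divides the length by at least $3$, since $d\ge3$ and the interval lies to the right of
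$d$. So the length of $I$ tends to $0$ as $y\to\infty$. If $y$ is large and some $X_j$ lies
in $[\sqrt y,y^2]$, then $T(\xi)$ or $T^2(\xi)$ lies in $I$. The distribution functions of
these two variables are uniformly continuous, by Lemma \ref{l:shadow}.
\end{proof}

\section{Counting the ends}\label{s:count}

We keep the notation of Section \ref{s:random}. Let $c_p=c(w_1\dots w_{p-1})$ be the
$p$-root given by Theorem \ref{t:roots}. It is uniformly distributed among the $p$-roots,
counted with multiplicity. For $y\ge1$, put
\[
J(y)=\max\{j\ge\eta: X_j\le y\},\qquad \Lambda(y)=\E\,k^{1-J(y)}.
\]
Since $\ls X_j=j-\eta$, we have
\begin{equation}\label{e:J}
J(d^y)=J(y)+1,\qquad \ls y-1\le J(y)-\eta\le\ls y .
\end{equation}
We will show that $\mu(c_p)=k^{J(p)-1}$ with high probability, and that the remaining
roots contribute little to \eqref{e:np}.

\subsection{A lower bound for the ramification index}

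Let $R$ be the least integer $R\ge2$ with the following property: for every $a\ge R$, all
words of length $a$ occur in $w_1\dots w_{d^{2a}}$. Splitting this word into disjoint
blocks of length $a$, we see that the probability that some word of length $a$ is missing
is at most $d^a\exp(1-d^a/a)$. Hence $\E R<\infty$, and the random variable
\[
Y=k^{1+\ls(6R)}
\]
is integrable.

\begin{lem}\label{l:exit}
Let $a\ge\max(R,L_j+1)$ be an integer. Then $L_{j+1}\le d^{2a}+1$. If also $d^{2a}<p$, then
$k^j$ divides $\mu(c_p)$.
\end{lem}

\begin{proof}
Let $u$ be a critical word of length $L_j$. Let $x$ be a critical letter and $x'$ a
non-critical one. The words $ux$ and $ux'$ are not equivalent, so one of them is not
critical. That word occurs in $w_1\dots w_{d^{2a}}$, say at position $i$. In particular,
$L_{j+1}\le i+L_j\le d^{2a}+1$. If $d^{2a}<p$, then $m_i(c_p)=L_j$ by \eqref{e:dict}. It
remains to apply Lemmas \ref{l:denom} and \ref{l:ram}(1).
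\end{proof}

\begin{lem}\label{l:dom}
Almost surely, for all $p\ge1$ and $y\ge1$,
\[
\frac1{\mu(c_p)}\le Yk^{-\ls p},\qquad k^{1-J(y)}\le Yk^{-\ls y}.
\]
\end{lem}

\begin{proof}
Put $a_1=R$ and $a_{j+1}=d^{3a_j}$. By Lemma \ref{l:exit} and induction, $L_j+1\le a_j$ for
all $j$. Also, $6a_{j+1}\le T(6a_j)$, and hence
\[
\ls(6a_j)\le j-1+\ls(6R).
\]
Let $j=\ls p-\ls(6R)-1$. If $j\ge1$, then $\ls a_{j+1}<\ls p$, and so $a_{j+1}<p$. By Lemma
\ref{l:exit}, we get $\mu(c_p)\ge k^j$. For $j\le0$ this inequality is trivial. This proves
the first claim.

For large $j$ we have $X_j\le2L_j\le6a_j$. So $j-\eta=\ls X_j\le j-1+\ls(6R)$, that is,
$-\eta\le\ls(6R)-1$. The second claim now follows from \eqref{e:J}.
\end{proof}

\subsection{Typical roots}

\begin{thm}\label{t:typical}
There are events $G_p$ with $\Prob(G_p)\to1$ on which $c_p$ is a simple zero of
$\Psi_{p-1}$, has period $p$, and satisfies $\mu(c_p)=k^{J(p)-1}\ge k$.
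\end{thm}

\begin{proof}
Put $y=\log_dp$ and $j=J(y)=J(p)-1$. Let $G_p$ be the event that the following conditions
hold.
\begin{enumerate}
\item No $X_i$ belongs to $[\sqrt y,y^2]$.
\item We have $j\ge1$ and $R\le\sqrt y$, and $X_i/2\le L_i\le2X_i$ for all $i\ge j$.
\item The word $w_1\dots w_{p-1}$ has no critical suffix whose length lies between $y^2/4$
and $p/3$.
\end{enumerate}
The probability of (1) tends to $1$ by Lemma \ref{l:window}. The probability of (2) tends
to $1$ by Lemma \ref{l:shadow}, since $J(y)\to\infty$ almost surely. For $s\le p/3$, there
are at most $k^s$ critical words of length $s$. They are determined by $w_1\dots w_{s-1}$,
which is independent of the last $s$ letters of $w_1\dots w_{p-1}$. So (3) fails with
probability at most $\sum_{s\ge y^2/4}\theta^s$. Thus $\Prob(G_p)\to1$.

We may take $G_p$ to be empty for finitely many $p$. So assume that $p$ is large and $G_p$
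occurs. Then $X_j<\sqrt y$ and $y^2<X_{j+1}<d^{\sqrt y}$. Put $L=L_{j+1}$. We obtain
\[
L_j\le2\sqrt y,\qquad y^2/2\le L\le p/3,\qquad r_j\ge y^2/4,\qquad L_{j+2}>p .
\]
Lemma \ref{l:exit}, with $a=\max(R,L_j+1)\le2\sqrt y+1$, shows that $k^j$ divides
$\mu(c_p)$.

We claim that $m_i(c_p)<L$ for $1\le i<p$. Suppose that $z_i\in C_L$. If $i+L\le p$, then
$r_{j+1}\le i$ by \eqref{e:dict}. This gives $L_{j+2}\le p$, a contradiction. Otherwise put
$s=p-i$, so that $1\le s<L$. The ball $f_{c_p}^s(C_L)$ has level $L-s$ and contains both
$z_p=0$ and $z_s$. Hence $z_s\in C_{L-s}$. If $s<r_j$, then $L-s>L_j$ and
$z_s\in C_{L_j}$. By \eqref{e:dict}, this contradicts the definition of $r_j$. So
$y^2/4\le r_j\le s<L\le p/3$. But $z_i\in C_s$, and so $w_i\dots w_{p-1}$ is a critical
suffix of length $s$. This contradicts (3) and proves the claim.

The numbers $\kappa_l$ with $l\le p$ are the same for $c_p$ as for $w$. By the claim and
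Lemma \ref{l:denom}, we have $k^j\gamma(m_i(c_p))\in\Z$ for $1\le i<p$. Lemma
\ref{l:ram}(2) completes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{t:general}]
The definition of $\Lambda$ involves only $d$ and $k$. By \eqref{e:J} and Lemma
\ref{l:dom},
\[
\E\,k^{1-\eta}\le k^{\ls y}\Lambda(y)\le\E\,Y .
\]
So $\Lambda$ is finite and positive, and $\Lambda(y)\asymp k^{-\ls y}$. Clearly, $\Lambda$
is non-increasing, and $\Lambda(d^y)=\Lambda(y)/k$ by \eqref{e:J}. It is continuous by
dominated convergence, since for a given $y$ almost surely no $X_j$ equals $y$.

By Lemma \ref{l:window}, we have $J(y^2)=J(y)$ outside an event $H_y$ whose probability
tends to $0$. Hence
\[
0\le\Lambda(y)-\Lambda(y^2)\le k^{-\ls y}\,\E(Y;H_y)=o(\Lambda(y)).
\]

Let $G_p$ be as in Theorem \ref{t:typical}. A word of length $p-1$ that has a continuation
in $G_p$ gives a simple zero of period $p$, and distinct such words give distinct zeros.
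So \eqref{e:np} and Theorem \ref{t:roots} imply that
\begin{equation}\label{e:sandwich}
\E\Bigl(\frac1{\mu(c_p)};G_p\Bigr)\le\frac{n_p}{d^{p-1}}\le\E\,\frac1{\mu(c_p)} .
\end{equation}
On $G_p$ we have $1/\mu(c_p)=k^{1-J(p)}$. By Lemma \ref{l:dom}, each of the two outer terms
of \eqref{e:sandwich} differs from $\Lambda(p)$ by at most $k^{-\ls p}\,\E(Y;G_p^c)$. Since
$Y$ is integrable and $\Prob(G_p^c)\to0$, this is $o(\Lambda(p))$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
The polynomial $F_{a,v}^p(a)-a$ has constant leading coefficient as a polynomial in $v$.
Hence all ends of $\Sc_p$ lie over $a=\infty$. We have $F_{a,v}(z)=(z-a)^2(z+2a)+v$. In the
coordinate $u=(a-z)/(3a)$, this map becomes
\[
u\mapsto\lambda u^2(1-u)+c,\qquad \lambda=-9a^2,\quad c=\frac{a-v}{3a}.
\]
This is our family with $d=3$ and $k=2$, but the base field is now
$\C((1/a))=\C((t^{1/2}))$. By (F1), the degree of a root $c$ over this field is
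$\mu'(c)=\mu(c)/\gcd(\mu(c),2)$. Therefore \eqref{e:np} and \eqref{e:sandwich} hold with
$N_p$ and $\mu'$ in place of $n_p$ and $\mu$. We always have $1/\mu'\le2/\mu$. On $G_p$ this
is an equality, since $\mu(c_p)$ is even there. The argument following
\eqref{e:sandwich} now gives $N_p\sim2\cdot3^{p-1}\Lambda(p)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:genus}]
For $p\ge2$ we have $\Lambda(p^2)\le\Lambda(p+1)\le\Lambda(p)$, and so
$\Lambda(p+1)\sim\Lambda(p)$. Also, $\Lambda(p)\to0$ and $\deg\Sc_p=3^{p-1}+O(3^{p/2})$. It
remains to use the Main Theorem and \eqref{e:genus}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:holo}]
We follow the strategy of Flajolet, Gerhold and Salvy \cite{fgs05}. Suppose that $b_p$
satisfies such a recurrence. Then $B(x)=\sum b_px^p$ satisfies a linear differential
equation with polynomial coefficients. It also has integer coefficients and a positive
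radius of convergence. By theorems of Chudnovsky and Katz (see \cite[\S3]{and00}), the
minimal equation of such a series has only regular singular points, with rational
exponents. Hence, as $x$ increases to $1/3$,
\[
B(x)\sim C(1-3x)^\alpha\,|\log(1-3x)|^\beta
\]
with $C\ne0$, a rational $\alpha$ and an integer $\beta\ge0$. On the other hand, $\Lambda$ is
slowly varying, and $3^{-p}b_p\sim\frac23\Lambda(p)$. The Abelian theorem for power series
\cite[Corollary 1.7.3]{bgt87} gives
\[
B(x)\sim\frac{2}{3(1-3x)}\,\Lambda\Bigl(\frac1{1-3x}\Bigr).
\]
It follows that $\alpha=-1$ and $\Lambda(y)\sim\frac32C(\log y)^\beta$. This is impossible,
since $\Lambda(y)\to0$.
\end{proof}

\section{Concluding remarks}

Theorem \ref{t:typical} explains where the iterated logarithm comes from. Each new principal
level reached by the critical orbit multiplies the ramification index by $k$, and the time
needed to reach a level is exponential in that level. So a typical cycle of period $p$
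reaches $\ls p+O(1)$ principal levels. The decay of $N_p/\deg\Sc_p$ is therefore too slow to
be identified from computed values.

Our answer is asymptotic. We do not give a closed formula for $N_p$, and Corollary
\ref{c:holo} rules out the most common kind of such a formula. The function $\Lambda$ is
defined as an expectation over random words. It is determined by its values on $[1,d]$, but
we have no simpler expression for them.

The structurally stable conjugacy classes of cubic polynomials with both critical points
escaping are governed by the same twisting \cite{dp17}. It is natural to expect a factor
$2^{-\ls n}$ in the number of such classes of level $n$ as well. We have not proved this.

\end{document}
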